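\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Coarse subspaces of the Hamming cube:\\ An obstruction for solvable and linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The infinite Hamming cube is the quasi-isometry type of every unbounded, boundedly generated homeomorphism group of a countable Stone space. It contains the $1$-skeleton of every countable CAT(0) cube complex, and it coarsely contains every finitely generated group of finite asymptotic dimension. Since it coarsely embeds in Hilbert space, so does everything that it contains. We show that this is not the only restriction, even for amenable groups.

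We exhibit a five-generated group of upper triangular $3\times 3$ matrices with no coarse embedding in the $1$-skeleton of any CAT(0) cube complex, of finite or infinite dimension. The same holds for $\SL_3(\Z[x,y])$ and for a finitely presented solvable linear group. None of these groups coarsely embeds in the homeomorphism group of a countable Stone space or in Thompson's group $V$. The obstruction combines the Lebesgue covering theorem with a Poincar\'e inequality for rank-one perturbations of a Gaussian matrix.
\end{abstract}

\section{Introduction}

A \emph{Cayley--Abels--Rosendal graph} for a Polish group is a countable connected graph carrying a continuous, vertex-transitive action of the group that has finitely many edge orbits and coarsely bounded stabilizers. Branman, Domat, Hoganson and Lyman~\cite{BDHL} introduced these graphs in order to compute quasi-isometry types in the framework of Rosendal~\cite{Rosendal}, and they built one for each boundedly generated homeomorphism group of a countable Stone space. Domat, Hoganson and Lyman~\cite{DHL} then showed that the unbounded graphs in this family are all quasi-isometric to the \emph{Hamming cube} $\cQ$. This is the set of finitely supported sequences of zeros and ones, where distance counts the places in which two sequences differ.

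In order to use such a model to tell groups apart, one needs to know what it can contain. The invariants computed for $\cQ$ in~\cite{DHL}, asymptotic dimension and coarse rank, are both infinite, so they exclude nothing.

The same question arises in cubical geometry. A \emph{median graph} is the $1$-skeleton of a CAT(0) cube complex, with its path metric. We make no assumption on dimension or local finiteness. The graph $\cQ$ is median, and every countable median graph embeds isometrically in it. Thus a finitely generated group coarsely embeds in $\cQ$ exactly when it can be ``coarsely cubulated.''

Geometric group theorists know good reasons for a group to have no proper \emph{action} on a median graph: it may be infinite with property~(T)~\cite{NibloRoller}, or it may have a distorted infinite cyclic subgroup~\cite{Haglund}. Neither prevents a coarse embedding. By a theorem of Dranishnikov~\cite{Dranishnikov}, every finitely generated group of finite asymptotic dimension coarsely embeds in a finite product of trees, and this includes $\SL_3(\Z)$ and the Heisenberg group. Familiar groups of infinite asymptotic dimension, such as Thompson's groups and $\Z\wr\Z$, even act properly on median graphs~\cite{Farley,CSV}. On the other side, distance in $\cQ$ is the square of a Hilbert distance, so a group that coarsely embeds in $\cQ$ coarsely embeds in Hilbert space. As far as we know, this has been the only available obstruction for finitely generated groups. It says nothing about amenable or linear groups, all of which coarsely embed in Hilbert space~\cite{BCV,GHW}.

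We give a new obstruction, which applies to groups that are both amenable and linear. Write $e_{ij}(f)$ for the elementary matrix with entry $f$ in position $(i,j)$, and let $W$ be the subgroup of $\GL_3\bigl(\Z[\tfrac12,x^{\pm1},y^{\pm1}]\bigr)$ generated by
\[
e_{12}(1),\qquad e_{23}(1),\qquad \diag(x,1,1),\qquad \diag(1,1,y^{-1}),\qquad \diag(1,1,\tfrac12).
\]
The group $W$ is upper triangular, and solvable of derived length three.

\begin{thmA}
Let $\Gamma$ be $W$ or $\SL_3(\Z[x,y])$. There is no coarse embedding of $\Gamma$ in
\begin{itemize}
\item a median graph, or
\item the group $\Homeo(X)$, for $X$ a countable Stone space.
\end{itemize}
Moreover, there is a finitely presented solvable linear group with the same property.
\end{thmA}

In particular, the Haagerup property, which all amenable groups enjoy, does not imply cubulability even up to coarse embedding. Theorem~A follows from a statement about free abelian groups. Let $M_m(\Z)\cong\Z^{m^2}$ be the additive group of $m\times m$ integer matrices.

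\begin{thmB}
Let $m\ge2$ and let $\varphi\colon M_m(\Z)\to\cQ$ be a coarse embedding. There exist $z\in M_m(\Z)$, $u\in\{-1,0,1\}^m$ and $v\in\Z^m$ with $|v|_\infty\le m^7$ such that
\[
d\bigl(\varphi(z),\varphi(z+uv^T)\bigr)\ge 10^{-9}\,m^{3/2}.
\]
\end{thmB}

The bound does not depend on the control functions of $\varphi$, and $\varphi$ need not be equivariant in any sense. The two groups in Theorem~A contain, for every $m$, a copy of $M_m(\Z)$ in which these rank-one matrices are commutators of word length $O(m\log m)$, so Theorem~B rules out a coarse embedding.

Here is the idea of the proof. Each coordinate of $\varphi$ defines a wall in $M_m(\Z)$. For topological reasons, there is a Gaussian cloud that is cut in a balanced way by at least $m^2$ walls. We show that a random rank-one move crosses each such wall with probability at least a constant times $m^{-1/2}$. Some move therefore crosses on the order of $m^{3/2}$ walls. The moves in question have real entries, and a Fourier argument lets us round them to integer ones.

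Two ingredients are borrowed. The topological step is an application of Lebesgue's covering theorem; theorems of this kind have been used to limit deterministic rounding schemes, for instance by Vander Woude, Dixon, Pavan, Radcliffe and Vinodchandran~\cite{Rounding}. To pass from a spectral estimate to an estimate for walls, we use the rotation argument of Kindler and O'Donnell~\cite{KO}, a relative of the Maurey--Pisier proof of the Gaussian Poincar\'e inequality. The closest earlier work on the cubical side that we know of is by Munro and Petyt~\cite{MunroPetyt}, whose coarse obstructions concern cocompact cubulation and finite-dimensional complexes.

We end this introduction with some consequences and limits of the method. The groups in Theorem~A do not coarsely embed in Thompson's groups or in any free solvable group (Corollary~\ref{cor:thompson}). The topological step alone shows that $\cQ$ coarsely contains no infinite-dimensional Banach space (Corollary~\ref{cor:banach}). This separates the groups $\Homeo(X)$ from $\ell^1$, which also has infinite coarse rank and coarsely embeds in Hilbert space. For elementary matrix groups of size at least three over a finitely generated domain, we decide coarse cubulability in every case but one, that of characteristic zero and transcendence degree one (Corollary~\ref{cor:rings}). We do not know whether a metabelian example exists, and we do not address the quasi-isometry classification of big mapping class groups, which is a main motivation for~\cite{DHL}.

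\section{Coarse embeddings and the Lebesgue covering theorem}

A map $\varphi$ between metric spaces is a \emph{coarse embedding} if there are nondecreasing functions $\rho_\pm\colon[0,\infty)\to[0,\infty)$, both tending to infinity, such that
\[
\rho_-(d(p,q))\le d(\varphi(p),\varphi(q))\le\rho_+(d(p,q))
\]
for all $p$ and $q$. Countable groups carry proper left-invariant metrics. Any two of these are coarsely equivalent, so an injective homomorphism of countable groups is a coarse embedding.

We regard $\cQ$ as a subset of both $\ell^1$ and $\ell^2$, so that $d(p,q)=\|p-q\|_1=\|p-q\|_2^2$. For vectors and matrices, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ denote the entrywise Euclidean inner product and norm, and $|\cdot|_\infty$ is the largest absolute value of an entry. The following standard fact reduces everything to the case of $\cQ$.

\begin{lem}\label{lem:median}
Every countable set of vertices of a median graph embeds isometrically in $\cQ$.
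\end{lem}

\begin{proof}
The distance between two vertices is the number of hyperplanes separating them~\cite{Sageev}. Fix a base vertex, and send each vertex to the indicator function of the finite set of hyperplanes separating it from the base vertex. Only countably many hyperplanes occur.
\end{proof}

It matters that our embeddings land in the $1$-skeleton. The vertices of an infinite-dimensional cube complex need not be coarsely dense in it, and a dense subspace of $\ell^2$ is itself a CAT(0) cube complex.

Suppose that $\varphi\colon\Z^k\to\cQ$ is a coarse embedding. We always extend it to $\R^k$ by setting $\varphi(p)=\varphi(\lfloor p\rfloor)$, where the floor is taken in each coordinate.

\begin{prop}\label{prop:walls}
Let $\varphi\colon\Z^k\to\cQ$ be a coarse embedding, let $\sigma>0$, and let $G$ and $G'$ be independent standard Gaussian vectors in $\R^k$. There exists $c\in\R^k$ such that
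\[
\E\,d\bigl(\varphi(c+\sigma G),\varphi(c+\sigma G')\bigr)\ge\tfrac38\,k.
\]
\end{prop}

\begin{proof}
There is a constant $A$ such that $d(\varphi(p),\varphi(q))\le A(1+|p-q|)$ for all $p,q\in\R^k$. Hence
\[
\Phi(c)=\E\,\varphi(c+\sigma G)
\]
defines a map $\R^k\to\ell^1$ with coordinates in $[0,1]$. It is continuous, by dominated convergence applied to the Gaussian density. Setting $D=A(1+\sigma\sqrt k)$, we have $\|\Phi(c)-\varphi(c)\|_1\le D$.

Let $\eta\colon[0,1]\to[0,1]$ equal $0$ on $[0,\frac14]$, equal $1$ on $[\frac34,1]$, and be linear in between. Let $\Psi$ be the result of applying $\eta$ to each coordinate of $\Phi$. Since $\eta$ is $2$-Lipschitz and fixes $0$ and $1$, we have $\|\Psi(c)-\varphi(c)\|_1\le2D$. Thus $\Psi(c)=\Psi(c')$ implies $d(\varphi(c),\varphi(c'))\le4D$. As $\varphi$ is a coarse embedding, there is $R$ such that every fiber of $\Psi$ has diameter less than $R$.

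The set $\Phi([0,R]^k)$ is compact in $\ell^1$, so only finitely many coordinates exceed $\frac14$ anywhere on it. Therefore $\Psi$ maps $[0,R]^k$ continuously to a finite-dimensional cube, and the images of opposite faces are disjoint compact sets.

We claim that the image does not lie in the $(k-1)$-skeleton of this cube. Otherwise, choose a finite closed cover of the skeleton of multiplicity at most $k$, fine enough that no member meets the images of two opposite faces, and pull it back to $[0,R]^k$. The result contradicts Lebesgue's covering theorem~\cite[Theorem IV.2]{HW}, which says that if no member of a finite closed cover of a $k$-cube meets two opposite faces, then some point lies in $k+1$ members.

So for some $c$, at least $k$ coordinates of $\Phi(c)$ lie in $(\frac14,\frac34)$. If a coordinate of $\Phi(c)$ has value $t$ in this interval, then $\varphi(c+\sigma G)$ and $\varphi(c+\sigma G')$ differ there with probability $2t(1-t)\ge\frac38$.
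\end{proof}

This proposition already settles the case of Banach spaces.

\begin{cor}\label{cor:banach}
No infinite-dimensional Banach space coarsely embeds in a median graph.
\end{cor}

\begin{proof}
Let $\psi$ be such an embedding, which we may assume takes values in the vertex set. Subdividing segments gives a constant $A$ with $d(\psi(p),\psi(q))\le A(1+\|p-q\|)$. Given $k$, choose an injective linear map $T$ from $\R^k$ to the Banach space, with norm so small that $\E\|T\lfloor c+G\rfloor-T\lfloor c+G'\rfloor\|\le1$ for all $c$. Apply Lemma~\ref{lem:median} and Proposition~\ref{prop:walls}, with $\sigma=1$, to the restriction of $\psi\circ T$ to $\Z^k$. We obtain $\frac38k\le2A$, which fails for large $k$.
\end{proof}

This argument shrinks a whole unit cube of $\Z^k$ to bounded size. In a finitely generated group, the $2^k$ vertices of such a cube have diameter at least a constant times $k$, because balls grow at most exponentially. We must therefore get by with far fewer short vectors.

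\section{Rank-one moves}

In this section we prove Theorem~B. Fix $m\ge2$. Let $G$ and $G'$ be $m\times m$ matrices of standard Gaussian entries, and let $u$ be uniform in $\{-1,1\}^m$, all independent. The matrix $P_u=uu^T/m$ is the orthogonal projection onto the line through $u$. Define
\[
G^u=(I-P_u)G+P_uG'.
\]
This is again a standard Gaussian matrix, and it differs from $G$ by a matrix of rank at most one. We first compare the move from $G$ to $G^u$ with the move from $G$ to $G'$. Then we compare it with the integer moves in Theorem~B.

\subsection{A Poincar\'e Inequality}

\begin{prop}\label{prop:poincare}
Every measurable map $f\colon M_m(\R)\to\cQ$ satisfies
\[
\E\,d\bigl(f(G),f(G')\bigr)\le10\sqrt m\;\E\,d\bigl(f(G),f(G^u)\bigr).
\]
\end{prop}

We recall what we need about the Hermite decomposition; see~\cite[Chapters 2 and 4]{Janson}. The space of square-integrable functions of $G$ is an orthogonal sum $\bigoplus_{n\ge0}H_n$, where $H_n$ is identified with the symmetric tensors in $M_m(\R)^{\otimes n}$. Write $F=\sum F_n$ accordingly. If $\widetilde G=\rho G+\sqrt{1-\rho^2}\,G'$ with $0\le\rho\le1$, then
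\begin{equation}\label{eq:OU}
\E\bigl(F(G)-F(\widetilde G)\bigr)^2=2\sum_n(1-\rho^n)\|F_n\|^2.
\end{equation}
For fixed $u$, let $\Pi_u$ be conditional expectation given $(I-P_u)G$. It preserves $H_n$ and acts there as $(I-P_u)^{\otimes n}$, where matrices act on $M_m(\R)$ by left multiplication. Given $u$ and $(I-P_u)G$, the matrices $G$ and $G^u$ are independent with the same law, so
\begin{equation}\label{eq:Gibbs}
\E\bigl(F(G)-F(G^u)\bigr)^2=2\sum_n\E_u\|F_n-\Pi_uF_n\|^2.
\end{equation}

\begin{lem}\label{lem:chaos}
For $\xi\in H_n$ we have $\E_u\|\xi-\Pi_u\xi\|^2\ge\frac15\min\{1,n/m\}\,\|\xi\|^2$.
\end{lem}

\begin{proof}
We may assume that $n\ge1$ and $\|\xi\|=1$. For a matrix $B$, let $B^{(a)}$ denote left multiplication by $B$ on the $a$th factor of $M_m(\R)^{\otimes n}$, and set $N(B)=\sum_{a=1}^nB^{(a)}$. We have $\Pi_uN(P_u)=0$ on $H_n$, and $\E_uP_u=I/m$. Therefore
\begin{equation}\label{eq:first}
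\E_u\bigl\langle N(P_u)\xi,\ \xi-\Pi_u\xi\bigr\rangle=\E_u\langle N(P_u)\xi,\xi\rangle=\frac nm.
\end{equation}

Next we bound the second moment. Let $E_{ij}$ be the matrix units and put $N_{ij}=N(E_{ij})$, so that $N_{ij}^*=N_{ji}$ and
\[
m\,N(P_u)=n+\sum_{i<j}u_iu_j(N_{ij}+N_{ji}).
\]
The functions $1$ and $u_iu_j$, for $i<j$, are orthonormal. Hence
\[
m^2\,\E_u\|N(P_u)\xi\|^2=n^2+\sum_{i<j}\|(N_{ij}+N_{ji})\xi\|^2\le n^2+2\sum_{i,j}\|N_{ij}\xi\|^2.
\]
Now
\[
\sum_{i,j}N_{ij}^*N_{ij}=\sum_{a,b=1}^n\Bigl(\sum_{i,j}E_{ji}^{(a)}E_{ij}^{(b)}\Bigr).
\]
When $a=b$, the inner sum is $m$ times the identity. When $a\ne b$, it is the isometry that exchanges the row indices of the $a$th and $b$th factors. Thus $\sum_{i,j}\|N_{ij}\xi\|^2\le nm+n^2$, and
\[
m^2\,\E_u\|N(P_u)\xi\|^2\le3n^2+2nm.
\]
Applying the Cauchy--Schwarz inequality to \eqref{eq:first}, we conclude that
\[
\E_u\|\xi-\Pi_u\xi\|^2\ge\frac{n}{3n+2m}\ge\frac15\min\{1,n/m\}.\qedhere
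\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
Both sides are sums over coordinates, so it suffices to treat one function $F$ with values in $\{0,1\}$. Let $T=\lfloor2\sqrt m\rfloor$ and $\rho=\cos(\pi/2T)$. Since $T\ge\frac65\sqrt m$, we have $1-\rho\le\pi^2/(8T^2)\le1/m$, and so $1-\rho^n\le\min\{1,n/m\}$.

Following~\cite{KO}, consider the matrices
\[
G_t=\cos\Bigl(\frac{\pi t}{2T}\Bigr)G+\sin\Bigl(\frac{\pi t}{2T}\Bigr)G',\qquad t=0,\dots,T.
\]
They run from $G$ to $G'$, and each pair $(G_t,G_{t+1})$ has the law of $(G,\widetilde G)$. By \eqref{eq:OU}, \eqref{eq:Gibbs} and Lemma~\ref{lem:chaos},
\[
\Prob\bigl(F(G_t)\ne F(G_{t+1})\bigr)\le5\,\Prob\bigl(F(G)\ne F(G^u)\bigr).
\]
If $F(G)\ne F(G')$, then $F$ changes value at one of the $T$ steps. Since $5T\le10\sqrt m$, a union bound finishes the proof.
\end{proof}

\begin{remark}
The union bound is where we use that $F$ takes only two values. For squared distances in Hilbert space, the identity map shows that the constant in Proposition~\ref{prop:poincare} would have to be $m$. That would give only a linear bound in Theorem~B, which is too weak for Theorem~A.
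\end{remark}

\subsection{Rounding to Integer Moves}

Fix a coarse embedding $\varphi\colon M_m(\Z)\to\cQ$ and set $\sigma=m^7$. Call $ab^T$ a \emph{short move} if $a\in\{-1,0,1\}^m$, $b\in\Z^m$ and $|b|_\infty\le\sigma$. Let
\[
L=\max\bigl\{d(\varphi(z),\varphi(z+w)) : z\in M_m(\Z),\ w\text{ a short move}\bigr\}.
\]
The maximum exists because these distances are bounded integers. Theorem~B is a lower bound for $L$. Changing one row at a time shows that, for integer matrices $z$ and $z'$,
\begin{equation}\label{eq:crude}
d(\varphi(z),\varphi(z'))\le mL\qquad\text{whenever }|z-z'|_\infty\le\sigma.
\end{equation}

\begin{prop}\label{prop:rounding}
For every $c\in M_m(\R)$ we have $\E\,d\bigl(\varphi(c+\sigma G),\varphi(c+\sigma G^u)\bigr)\le10^7L$.
\end{prop}

The difficulty is that rounding a real rank-one move leaves an error that typically has large rank, for which \eqref{eq:crude} is too crude. The next two lemmas show that on average such an error costs only a constant times $L$. Let $a$ and $b$ be random vectors whose $2m$ entries are independent and equal to $-1$, $0$, $1$ with probabilities $\frac14$, $\frac12$, $\frac14$. Then $S=ab^T$ is a random short move. Put $K=4\cdot6400\cdot80=2{,}048{,}000$.

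\begin{lem}\label{lem:gap}
Every matrix $\theta$ with entries in $[-\pi,\pi]$ satisfies
\[
\min\{1,|\theta|^2\}\le K\;\E\sin^2\bigl(\tfrac12\langle\theta,S\rangle\bigr).
\]
\end{lem}

\begin{proof}
For $\lambda\in\R^m$, write $s(\lambda)=\sum_j\sin^2(\lambda_j/2)$. We have $\E\cos\langle\lambda,b\rangle=\prod_j\cos^2(\lambda_j/2)\le e^{-s(\lambda)}$, and therefore
\begin{equation}\label{eq:vector}
\E\sin^2\bigl(\tfrac12\langle\lambda,b\rangle\bigr)\ge\tfrac12\bigl(1-e^{-s(\lambda)}\bigr)\ge\tfrac14\min\{1,s(\lambda)\}.
\end{equation}
Assume that $\theta\ne0$ and let $\theta_1,\dots,\theta_m$ be its columns. Set $Z_j=\sin^2(\frac12\langle\theta_j,a\rangle)$ and $Z=\sum_jZ_j$. Conditioning on $a$ and applying \eqref{eq:vector} with $\lambda=\theta^Ta$ gives
\[
\E\sin^2\bigl(\tfrac12\langle\theta,S\rangle\bigr)\ge\tfrac14\,\E\min\{1,Z\}.
\]

Let $t_j=\min\{1,|\theta_j|^2\}$ and $t=\sum_jt_j$, so that $t\ge\min\{1,|\theta|^2\}$. Since $s(\theta_j)\ge|\theta_j|^2/\pi^2$, a second use of \eqref{eq:vector} gives $\E Z_j\ge t_j/40$. Expanding the fourth power gives $\E\langle\theta_j,a\rangle^4\le\frac34|\theta_j|^4$, so $\E Z_j^2\le t_j^2$. Thus $\E Z\ge t/40$ and, by Minkowski's inequality, $\E Z^2\le t^2$. The Paley--Zygmund inequality now yields
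\[
\Prob(Z\ge t/80)\ge\frac{(\E Z)^2}{4\,\E Z^2}\ge\frac1{6400}.
\]
Hence $\E\min\{1,Z\}\ge\min\{1,t\}/(6400\cdot80)$, as required.
\end{proof}

By a \emph{box} we mean a set $B=z_0+\{0,\dots,m^3-1\}^{m\times m}$ with $z_0\in M_m(\Z)$.

\begin{lem}\label{lem:box}
Let $\omega$ be a random matrix with entries in $\{-1,0,1\}$ such that $\E\langle\theta,\omega\rangle^2\le|\theta|^2$ for all $\theta\in M_m(\R)$. If $Y$ is uniform in a box $B$ and independent of $\omega$, then
\[
\E\,d\bigl(\varphi(Y),\varphi(Y+\omega)\bigr)\le(3K+2)L.
\]
\end{lem}

\begin{proof}
Define $g\colon M_m(\Z)\to\ell^2$ to be $\varphi-\varphi(z_0)$ on $B$ and zero elsewhere. For a matrix $w$ with entries in $\{-1,0,1\}$, set
\[
e(w)=\frac1{|B|}\sum_{z\in B}d(\varphi(z),\varphi(z+w)),\qquad
\cE(w)=\frac1{|B|}\sum_{z\in M_m(\Z)}\|g(z+w)-g(z)\|_2^2.
\]
The terms of the two sums agree when $z$ and $z+w$ both lie in $B$, and there is no contribution when neither does. Exactly one of them lies in $B$ for at most $2m^2|B|/m^3$ values of $z$, and by \eqref{eq:crude} every term lies in $[0,mL]$. Hence
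\[
|e(w)-\cE(w)|\le2L.
\]
In particular $\cE(S)\le3L$, since $e(S)\le L$.

By Plancherel's theorem, there is a finite positive measure $\mu$ on $[-\pi,\pi]^{m\times m}$, with density proportional to $\|\widehat g(\theta)\|_2^2$, such that for every $w$,
\[
\cE(w)=\int\sin^2\bigl(\tfrac12\langle\theta,w\rangle\bigr)\,d\mu(\theta).
\]
The hypothesis on $\omega$ gives $\E\sin^2(\frac12\langle\theta,\omega\rangle)\le\min\{1,|\theta|^2\}$. Lemma~\ref{lem:gap} then gives $\E\,\cE(\omega)\le K\,\E\,\cE(S)\le3KL$. We conclude that $\E\,e(\omega)\le(3K+2)L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rounding}]
Write $X=c+\sigma G$. Then
\[
c+\sigma G^u=X+uv^T,\qquad\text{where}\quad v=\frac\sigma m(G'-G)^Tu.
\]
Split $v=v_0+r$ with $v_0\in\Z^m$ and $r\in[-\frac12,\frac12)^m$. We pass from $X$ to $X+uv^T$ by way of $X+ur^T$.

The floors of $X+ur^T$ and $X+uv^T$ differ by exactly $uv_0^T$, which is a sum of at most $1+|v_0|_\infty/\sigma$ short moves. Since $|v_0|_\infty\le2|v|$ and $\E|v|^2=2\sigma^2$, we obtain
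\begin{equation}\label{eq:integerpart}
\E\,d\bigl(\varphi(X+ur^T),\varphi(X+uv^T)\bigr)\le(1+2\sqrt2)L\le4L.
\end{equation}

It remains to bound the expectation of $\Delta=d(\varphi(X),\varphi(X+ur^T))$. This is a function of $(X,u,r)$, and it takes values in $[0,mL]$ by \eqref{eq:crude}. We will replace the law of $(X,u,r)$ by a simpler one, using the following observation. Partition $\R$ into intervals of length $l$, and replace the density of a Gaussian with standard deviation $\tau$ by its average on each interval. The density is unimodal with maximum $1/(\tau\sqrt{2\pi})$, so the law changes by at most $l/\tau$ in total variation.

Given $X$ and $u$, the entries of $v$ are independent Gaussians with standard deviation $\sigma/\sqrt m$. So the conditional law of $r$ is within $m^{3/2}/\sigma$ of the uniform law on $[-\frac12,\frac12)^m$. Likewise, the law of $X$ is within $m^2\cdot m^3/\sigma$ of a mixture of uniform laws on cubes $z_0+[0,m^3)^{m\times m}$ with $z_0\in M_m(\Z)$. These two errors sum to at most $1/m$. At the cost of changing $\E\Delta$ by at most $L$, we may therefore assume that $X$, $u$ and $r$ are independent, that $r$ is uniform, and that the law of $X$ is such a mixture.

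Condition on the cube. Then $Y=\lfloor X\rfloor$ is uniform in a box, and $X-Y$ is uniform in $[0,1)^{m\times m}$ and independent of $Y$. The matrix
\[
\omega=\lfloor X-Y+ur^T\rfloor
\]
is independent of $Y$, has entries in $\{-1,0,1\}$, and satisfies $\Delta=d(\varphi(Y),\varphi(Y+\omega))$. Given $u$ and $r$, its entries are independent, with means $u_ir_j$ and variances at most $\frac14$. Thus for every $\theta$,
\[
\E\langle\theta,\omega\rangle^2\le\tfrac14|\theta|^2+\E(u^T\theta r)^2=\bigl(\tfrac14+\tfrac1{12}\bigr)|\theta|^2.
\]
Lemma~\ref{lem:box} applies, and under the original law we obtain $\E\Delta\le(3K+3)L$. Adding \eqref{eq:integerpart} gives the bound $(3K+7)L\le10^7L$.
\end{proof}

The three propositions together prove the lower bound on $L$.

\begin{proof}[Proof of Theorem~B]
Let $c$ be given by Proposition~\ref{prop:walls} with $k=m^2$ and $\sigma=m^7$. Apply Proposition~\ref{prop:poincare} to the map $f(p)=\varphi(c+\sigma p)$, and then apply Proposition~\ref{prop:rounding}. This gives
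\[
\tfrac38m^2\le\E\,d\bigl(f(G),f(G')\bigr)\le10\sqrt m\;\E\,d\bigl(f(G),f(G^u)\bigr)\le10^8\sqrt m\,L,
\]
so $L\ge10^{-9}m^{3/2}$.
\end{proof}

\section{Examples: Solvable Groups and Linear Groups}

We now prove Theorem~A. The first step is to turn Theorem~B into a criterion for groups. We then check the criterion for $W$ and for $\SL_3(\Z[x,y])$, and finally return to homeomorphism groups.

\begin{prop}\label{prop:criterion}
Let $\Gamma$ be a finitely generated group. Suppose that for each $m\ge2$ there is an injective homomorphism $\iota_m\colon M_m(\Z)\to\Gamma$ taking every short move to an element of word length at most $\ell_m$, where $\ell_m/m^{3/2}\to0$. Then $\Gamma$ does not coarsely embed in any median graph.
\end{prop}

\begin{proof}
Otherwise, Lemma~\ref{lem:median} gives a coarse embedding $\psi\colon\Gamma\to\cQ$. It is $A$-Lipschitz for the word metric, for some $A$. Each $\psi\circ\iota_m$ is a coarse embedding, so Theorem~B gives $10^{-9}m^{3/2}\le A\ell_m$ for all $m\ge2$. This is a contradiction.
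\end{proof}

Both examples rest on the identity
\begin{equation}\label{eq:commutator}
[e_{12}(f),e_{23}(g)]=e_{13}(fg),
\end{equation}
where $[p,q]=pqp^{-1}q^{-1}$. If $f$ is a polynomial in $x$ and $g$ is a polynomial in $y$, then the coefficients of $fg$ form a matrix of rank at most one.

\subsection{The Triangular Group}

\begin{lem}\label{lem:W}
The group $W$ satisfies the hypothesis of Proposition~\ref{prop:criterion} with $\ell_m=O(m\log m)$.
\end{lem}

\begin{proof}
Write $s=\diag(x,1,1)$, $t=\diag(1,1,y^{-1})$ and $h=\diag(1,1,\frac12)$. Then
\[
s\,e_{12}(f)\,s^{-1}=e_{12}(xf),\qquad t\,e_{23}(g)\,t^{-1}=e_{23}(yg),\qquad h\,e_{23}(g)\,h^{-1}=e_{23}(2g).
\]
By the last relation and binary expansion, $e_{23}(n)$ has length at most $3\log_2|n|+1$ for each nonzero integer $n$. Let $uv^T$ be a short move, and set $f=\sum_{i=1}^mu_ix^i$ and $g=\sum_{j=1}^mv_jy^j$. We have
\begin{align*}
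e_{12}(f)&=s\,e_{12}(u_1)\,s\,e_{12}(u_2)\cdots s\,e_{12}(u_m)\,s^{-m},\\
e_{23}(g)&=t\,e_{23}(v_1)\,t\,e_{23}(v_2)\cdots t\,e_{23}(v_m)\,t^{-m}.
\end{align*}
These elements have lengths at most $3m$ and $m(21\log_2m+3)$. By \eqref{eq:commutator}, the element $e_{13}(fg)$ lies in $W$ and has length $O(m\log m)$. Short moves generate $M_m(\Z)$, so
\[
\iota_m(z)=e_{13}\Bigl(\sum_{i,j}z_{ij}x^iy^j\Bigr)
\]
defines an injective homomorphism to $W$, and it takes $uv^T$ to $e_{13}(fg)$.
\end{proof}

\subsection{The Special Linear Group}

By a theorem of Suslin~\cite{Suslin}, the group $\SL_3(\Z[x,y])$ is generated by elementary matrices. It is therefore generated by the finitely many $e_{ij}(1)$, $e_{ij}(x)$ and $e_{ij}(y)$. Since $x$ and $y$ are no longer units, we replace the monomials by another basis.

\begin{lem}\label{lem:SL}
The group $\SL_3(\Z[x,y])$ satisfies the hypothesis of Proposition~\ref{prop:criterion} with $\ell_m=O(m\log m)$.
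\end{lem}

\begin{proof}
Define polynomials by $p_{-1}=0$, $p_0=1$ and $p_{j+1}(y)=y\,p_j(y)-p_{j-1}(y)$, so that $p_j$ is monic of degree $j$. Set
\[
t=\begin{pmatrix}y&-1&0\\1&0&0\\0&0&1\end{pmatrix},\qquad\tau(g,g')=e_{13}(g)\,e_{23}(g').
\]
Then $t\,\tau(g,g')\,t^{-1}=\tau(yg-g',g)$, so $t^je_{13}(n)t^{-j}=\tau(np_j(y),np_{j-1}(y))$. Let $uv^T$ be a short move and put $g=\sum_{j=1}^mv_jp_j(y)$. For some polynomial $g'$ we have
\[
t\,e_{13}(v_1)\,t\,e_{13}(v_2)\cdots t\,e_{13}(v_m)\,t^{-m}=\tau(g,g').
\]
The matrix $e_{13}(n)$ has length $O(\log(2+|n|))$ already in $\SL_3(\Z)$~\cite{LMR}. Hence $\tau(g,g')$ has length $O(m\log m)$, and so does
\[
[e_{21}(1),\tau(g,g')]=e_{23}(g).
\]

The same argument in the variable $x$ bounds the length of $e_{23}(f)$, where $f=\sum_{i=1}^mu_ip_i(x)$. Conjugating by a cyclic permutation matrix bounds the length of $e_{12}(f)$. By \eqref{eq:commutator}, the element $e_{13}(fg)$ has length $O(m\log m)$. The products $p_i(x)p_j(y)$ are linearly independent, so we may take $\iota_m(z)=e_{13}\bigl(\sum_{i,j}z_{ij}p_i(x)p_j(y)\bigr)$.
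\end{proof}

\subsection{Homeomorphism Groups and Other Consequences}

Let $X$ be a countable Stone space, that is, a countable compact Hausdorff space. The group $\Homeo(X)$ with the compact--open topology is locally bounded~\cite[Theorem A]{BDHL}, so its canonical coarse structure is given by a metric~\cite{Rosendal}. By~\cite[Theorem A]{DHL}, it is coarsely equivalent to a point, to $\cQ$, or to the set of leaves of a tree. In each case it coarsely embeds in a median graph.

\begin{proof}[Proof of Theorem~A]
Proposition~\ref{prop:criterion} and Lemmas~\ref{lem:W} and~\ref{lem:SL} show that neither group coarsely embeds in a median graph. By the preceding paragraph, neither coarsely embeds in $\Homeo(X)$.

Thomson~\cite{Thomson} proved that every finitely generated solvable linear group is a subgroup of a finitely presented solvable linear group. Apply this to $W$. A coarse embedding of the larger group would restrict to a coarse embedding of $W$.
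\end{proof}

\begin{cor}\label{cor:thompson}
The groups in Theorem~A do not coarsely embed in Thompson's groups $F$, $T$ or $V$, in any iterated wreath product of finitely generated free abelian groups, or in any free solvable group of finite rank.
\end{cor}

\begin{proof}
The group $V$, which contains $F$ and $T$, acts metrically properly on a median graph~\cite{Farley}. The class of finitely generated groups with such an action contains $\Z^n$ and is closed under wreath products~\cite{CSV,Genevois}. Free solvable groups are subgroups of the resulting iterated wreath products, by the Magnus embedding. In each case an orbit map is a coarse embedding in a median graph.
\end{proof}

Finally, we compare Theorem~A with what is known in the positive direction. For a ring $R$, let $E_n(R)$ be the group generated by the $n\times n$ elementary matrices.

\begin{cor}\label{cor:rings}
Let $R$ be a finitely generated commutative domain with fraction field $\mathbb K$, and let $n\ge3$. The group $E_n(R)$
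\begin{itemize}
\item coarsely embeds in $\cQ$ if $\mathbb K$ has positive characteristic or is a number field, and
\item does not coarsely embed in $\cQ$ if $\mathbb K$ has characteristic zero and transcendence degree at least two.
\end{itemize}
\end{cor}

\begin{proof}
The group $E_n(R)$ is finitely generated. Finitely generated linear groups have finite asymptotic dimension in positive characteristic~\cite{GTY} and over number fields~\cite{Ji}. In the first case, $E_n(R)$ therefore coarsely embeds in a finite product of trees~\cite{Dranishnikov}, and hence in $\cQ$ by Lemma~\ref{lem:median}.

In the second case, $R$ contains a copy of $\Z[x,y]$. So $E_n(R)$ contains $E_3(\Z[x,y])=\SL_3(\Z[x,y])$, and Theorem~A applies.
\end{proof}

\end{document}
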